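\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\CC}{\mathcal C}
\newcommand{\Ss}{\mathcal S}
\newcommand{\VV}{\mathcal V}
\newcommand{\Oh}{\mathcal O}
\newcommand{\FO}{\mathrm{FO}}
\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\AW}{\mathrm{AW}[*]}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\ltp}{\mathrm{ltp}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

\title{Elementary First-Order Model Checking\\ on Hereditary Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
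We determine the hereditary graph classes on which first-order model checking is fixed-parameter tractable with an elementary dependence on the formula. Under a non-uniform version of $\FPT\ne\mathrm W[1]$, they are exactly the classes of bounded elementary rank, that is, those in which short formulas cannot define large trees of some fixed depth. The algorithm is unconditional. It rests on a decomposition theorem: every graph from a class of bounded rank is described by a tree of bounded depth with links, computable in cubic time, and these trees form a sparse class of bounded tree rank. We also characterize bounded rank by forbidden induced subgraphs and, for hereditary classes, by the collapse of the first-order alternation hierarchy. This answers questions of Gajarsk\'y, Pilipczuk, Soko\l owski, Stamoulis and Toru\'nczyk (LICS~'24).
\end{abstract}

\section{Introduction}\label{sec:intro}

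We study how the cost of model checking first-order logic ($\FO$) depends on the formula. Call a function \emph{elementary} if it is bounded by a tower of exponentials of fixed height. Model checking is \emph{elementarily fpt} on a graph class $\CC$ if some algorithm decides whether a sentence $\phi$ holds in a graph $G\in\CC$ in time $f(|\phi|)\cdot|G|^c$, where $f$ is elementary and $c$ is a constant.

If every computable $f$ is allowed, the picture is now complete. Tractability was proved for nowhere dense classes~\cite{GKS}, for their transductions~\cite{DMS}, for monadically stable classes~\cite{DEMMPT}, and recently for all monadically dependent classes~\cite{DMT}. The last result is optimal among \emph{hereditary} classes, those closed under induced subgraphs. None of these algorithms can be made elementary, because Frick and Grohe~\cite{FG} ruled this out already for trees, unless $\FPT=\AW$. Elementary algorithms do exist for bounded degree~\cite{FG}, bounded shrubdepth~\cite{GH} and bounded pathwidth~\cite{Lampis}.

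For sparse graphs, the dividing line was found by Gajarsk\'y, Pilipczuk, Soko\l owski, Stamoulis and Toru\'nczyk~\cite{GPSST}. Let $T_{d,k}$ be the complete $k$-ary tree of depth $d$. A class has \emph{bounded tree rank} if there are a number $d$ and a function $g$ such that, for every $r$, no member contains as a subgraph a subdivision of $T_{d,g(r)}$ with paths of length at most $r$. If $g$ is elementary, the class has \emph{bounded elementary tree rank}.

\begin{theorem}[\cite{GPSST}]\label{thm:sparse}
Model checking is elementarily fpt on every class of bounded elementary tree rank. Unless $\FPT=\AW$, every subgraph-closed class on which model checking is elementarily fpt has bounded tree rank.
\end{theorem}

For dense graphs, the same authors proposed to replace subdivisions by transductions. A formula $\psi(x,y)$ \emph{transduces} a graph $F$ from $G$ if $F$ is an induced subgraph of the graph defined by $\psi$ in some vertex coloring of $G$.

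\begin{definition}\label{def:rank}
A class $\CC$ has \emph{bounded rank} if there are a number $d$ and a function $g$ such that no formula $\psi$ transduces $T_{d,g(|\psi|)}$ from a graph in $\CC$. If $g$ is elementary, then $\CC$ has \emph{bounded elementary rank}.
\end{definition}

They conjectured that these notions govern elementary model checking on hereditary classes, and also the collapse of the $\FO$ alternation hierarchy. The closest result we know of is due to Gajarsk\'y and McCarty~\cite{GM}, who compute sparse preimages for graphs interpreted in classes of tree rank~$2$.

A natural approach is to represent the input by a sparse structure. Dreier, Gajarsk\'y, Kiefer, Pilipczuk and Toru\'nczyk~\cite{DGKPT} showed that transductions of bounded expansion classes are represented by \emph{bushes}, which are trees of bounded depth with sparse links between nodes. Dreier, Gajarsk\'y and Pilipczuk~\cite{DGP} compute sparse representations for these classes in polynomial time. Bounded rank, however, only says what cannot be defined, and it does not come with a sparse preimage. The lower bound poses a separate problem. Definition~\ref{def:rank} allows colors and a large ambient graph, while a reduction has to work with small uncolored graphs.

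\paragraph*{Our contribution.} We extend Theorem~\ref{thm:sparse} to all hereditary classes. We also close the gap between its two halves, using the following hypothesis.
\begin{itemize}
\item[(H)] For every $c$ there is $s$ such that, for all sufficiently large $N$, no Boolean circuit of size $N^c$ decides whether an $N$-vertex graph has a clique of size $s$.
\end{itemize}
This is the non-uniform, almost-everywhere form of $\FPT\neq\mathrm W[1]$. It follows from the corresponding form of the Exponential Time Hypothesis.

\begin{theorem}\label{thm:main}
Let $\CC$ be a class of graphs.
\begin{enumerate}[label=(\alph*),nosep]
\item If $\CC$ has bounded elementary rank, then model checking is elementarily fpt on $\CC$, also when the input is vertex-colored.
\item Suppose that $\CC$ is hereditary and model checking is elementarily fpt on $\CC$. If $\FPT\ne\AW$, then $\CC$ has bounded rank. If \textup{(H)} holds, then $\CC$ has bounded elementary rank.
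\end{enumerate}
\end{theorem}

So under (H), a hereditary class admits elementarily fpt model checking if and only if it has bounded elementary rank. The algorithm receives only the graph. The degree of the polynomial depends on the class, and we do not optimize the height of the tower.

Both halves come from a structure theorem involving two new notions. A \emph{near-twin tree} (Section~\ref{sec:trees}) is a rooted tree on the vertex set of the graph, in which every vertex has a few links recording where it differs from its parent. It plays the role of a bush, and is built by a greedy procedure. A \emph{tree pattern} (Section~\ref{sec:patterns}) is an induced subgraph that resembles a subdivided tree with edges complemented separately at each depth. A class is \emph{pattern-free} if it avoids large half-graphs and large tree patterns of some fixed depth.

\begin{theorem}\label{thm:structure}
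The following conditions are equivalent for a class of graphs $\CC$.
\begin{enumerate}[label=(\roman*),nosep]
\item $\CC$ has bounded rank.
\item $\CC$ is pattern-free.
\item The graphs in $\CC$ have near-twin trees of bounded depth, computable in cubic time, that form a class of bounded tree rank.
\item $\CC$ can be transduced from a class of binary structures of bounded tree rank.
\end{enumerate}
The elementary versions of these four conditions are also equivalent.
\end{theorem}

For example, Theorem~\ref{thm:main}(a) applies to every transduction of a class that excludes a tree as a topological minor.

Our last result concerns expressive power. Say that the \emph{alternation hierarchy collapses} on $\CC$ if there is a number $a$ such that every formula, with any number of colors, is equivalent to a $\Sigma_a$ formula on all colorings of graphs from $\CC$. The subgraph-closed case of the next theorem is in~\cite{GPSST}.

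\begin{theorem}\label{thm:collapse}
The alternation hierarchy collapses on a hereditary class $\CC$ if and only if $\CC$ has bounded rank.
\end{theorem}

The new arguments are in Sections~\ref{sec:patterns}, \ref{sec:trees} and~\ref{sec:decoding}. They show that a failure of the greedy procedure produces a tree pattern, and that a tree pattern reveals its tree without the help of colors. Several ingredients come from earlier work. Near-twins were used to reverse interpretations in~\cite{GHLOR,GM}, and trees with correcting links appear as signed tree models in~\cite{BDSZ}. Hardness for hereditary classes was derived from flipped induced patterns in~\cite{DEMMPT}. Our encoding of graphs in shallow trees follows~\cite{FG}. Section~\ref{sec:types} reproves the algorithmic half of Theorem~\ref{thm:sparse} in the form that we need.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Graphs and structures.} Graphs are finite, simple and nonempty. We write $A(x,y)\in\{0,1\}$ for adjacency, with $A(x,x)=0$. A vertex $z$ \emph{distinguishes} $x$ and $y$ if $A(z,x)\ne A(z,y)$; it may be equal to one of them. A \emph{ladder}, or half-graph, of order $m$ consists of vertices $a_1,\dots,a_m,b_1,\dots,b_m$ such that $A(a_i,b_j)=1$ exactly when $i\le j$.

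Structures have unary relations, called colors, and binary relations. Distances and tree rank refer to their Gaifman graphs. A class is transduced from another class if a single formula transduces all its members. We put $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$. All bounding functions $g$ are taken to be nondecreasing, and elementary ones are taken to be of the form $\exp_j$.

For $z\ge1$, let $\Ss_0(z)=[z+1]$, and let $\Ss_{j+1}(z)$ be the family of nonempty subsets of $\Ss_j(z)$. By induction,
\begin{equation}\label{eq:sets}
\exp_j(z)<|\Ss_j(z)|\le\exp_j(z+1).
\end{equation}

\paragraph{Trees.} The nodes of depth $h$ in $T_{d,k}$ are the sequences in $[k]^h$. We write $|u\wedge v|$ for the depth of the lowest common ancestor of $u$ and $v$. The \emph{shape} of a tuple of leaves records, for every two entries $u,v$, the number $|u\wedge v|$ and their lexicographic order. We use a standard form of Ramsey's theorem.

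\begin{lemma}\label{lem:ramsey}
For fixed $d$ and $s$ there is an elementary function $K(k,c)$ with the following property. For every $c$-coloring of the $s$-tuples of leaves of $T_{d,K(k,c)}$, there is a rooted subtree isomorphic to $T_{d,k}$ in which the color of a tuple depends only on its shape.
\end{lemma}
\begin{proof}
By Ramsey's theorem, there is a set $Y$ of $dk^d$ numbers such that the color of a tuple in $(Y^d)^s$ depends only on the order type of its $ds$ coordinates. Number the non-root nodes of $T_{d,k}$ increasingly by elements of $Y$, level by level and lexicographically within each level. Map each node to the sequence of numbers along its branch. The shape of a tuple then determines the order type of the coordinates of its image.
\end{proof}

\paragraph{First-order types.} Let $\tp_0(\bar a)$ be the atomic type of a tuple $\bar a$. Let $\tp_{i+1}(\bar a)$ consist of $\tp_0(\bar a)$ and the set of all $\tp_i(\bar av)$. This \emph{rank-$i$ type} determines which formulas of quantifier rank $i$ hold for $\bar a$, and is itself defined by such a formula. The type of a structure is that of the empty tuple.

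We need Gaifman's theorem~\cite{Gaifman} with bounds that do not depend on the signature, so we recall its usual proof by games. Fix $q\ge 1$ and put
\[r_0=q_0=0,\qquad r_{i+1}=7r_i+3,\qquad q_{i+1}=q_i+r_{i+1}+q,\qquad q^*=q_q .\]
Thus $q^*=2^{\Oh(q)}$. The \emph{local type} $\ltp_i(\bar a)$ is the rank-$q_i$ type of $\bar a$ in the substructure induced by its $r_i$-neighborhood. A \emph{basic sentence} states, for some $i<q$, $s\le q$ and $\tau$, that there are $s$ elements $v$ with $\ltp_i(v)=\tau$ at pairwise distance more than $4r_i+2$.

\begin{lemma}\label{lem:gaifman}
Let $\bar a$ and $\bar b$ be tuples of length $q-i$ in two structures, possibly equal, that satisfy the same basic sentences. If $\ltp_i(\bar a)=\ltp_i(\bar b)$, then $\tp_i(\bar a)=\tp_i(\bar b)$. In particular, every sentence of rank $q$ is equivalent to a Boolean combination of basic sentences.
\end{lemma}
\begin{proof}
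The case $i=0$ is trivial. Suppose that $\ltp_{i+1}(\bar a)=\ltp_{i+1}(\bar b)$ and let $v$ be given. By induction and symmetry, it suffices to find $v'$ with $\ltp_i(\bar av)=\ltp_i(\bar bv')$. Put $\rho=2r_i+1$. If $v$ is within distance $3\rho$ of $\bar a$, then $\ltp_{i+1}(\bar a)$ records the existence of such an element together with $\ltp_i(\bar av)$, so $v'$ exists.

Otherwise, let $\tau=\ltp_i(v)$. Any element of local type $\tau$ at distance more than $\rho$ from $\bar b$ can serve as $v'$, because the type of a disjoint union is determined by the types of its parts. Suppose that there is none. In the second structure, take a largest set of elements of local type $\tau$ at pairwise distance more than $2\rho$. It lies within distance $\rho$ of $\bar b$, so its size $s$ is at most $|\bar b|<q$, and its existence is recorded in $\ltp_{i+1}(\bar b)$. Hence there is such a set of size $s$ within distance $\rho$ of $\bar a$. Adding $v$ to it shows that the structures disagree on a basic sentence, a contradiction.
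\end{proof}

\section{Tree patterns}\label{sec:patterns}

In this section, we define the obstructions to bounded rank and give a criterion for finding them.

\begin{definition}\label{def:pattern}
A \emph{tree pattern} of depth $d$, length $\ell$ and branching $k\ge2$ in a graph consists of a nondecreasing surjection $\delta\colon[\ell]\to[d]$ and pairwise distinct vertices $x_i(u)$, for $i\in[\ell]$ and $u\in[k]^{\delta(i)}$, such that for some function $M$:
\begin{enumerate}[label=\textup{(P\arabic*)},nosep]
\item $A(x_i(u),x_j(v))=M(i,j,|u\wedge v|)$ for all $i,j,u,v$;
\item $M(i,i+1,\delta(i))\ne M(i,i+1,\delta(i)-1)$ for all $i<\ell$.
\end{enumerate}
The pair $(\delta,M)$ is the \emph{template} of the pattern.

A class is \emph{pattern-free} if there are $m$, $d$ and a function $g$ such that its members contain no ladder of order $m$ and, for every $\ell$, no tree pattern of depth $d$, length $\ell$ and branching $g(\ell)$. In the elementary version of this condition, $g$ is elementary.
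\end{definition}

Condition (P2) says that the next vertex along a branch distinguishes $x_i(u)$ from its copies at the siblings of $u$. One example is a forest of complete trees, subdivided uniformly at each depth. A dense example is the cograph in which distinct vertices are adjacent when $|u\wedge v|$ is odd.

Patterns will be extracted from the following objects. An \emph{array} of depth $e$ and branching $k$ in $G$ is a finite family of maps $x\colon[k]^e\to V(G)$, called \emph{roles}. It is \emph{homogeneous} if for all roles $x,y$, the shape of $(u,v)$ determines whether $x(u)$ and $y(v)$ are equal and whether they are adjacent. It is \emph{symmetric} if, moreover, their adjacency depends only on $h=|u\wedge v|$. We then denote it by $M(x,y,h)$.

A role $x$ has \emph{depth at most $h$} if $x(u)$ depends only on the first $h$ coordinates of $u$. In a symmetric array, this implies
\begin{equation}\label{eq:depth}
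M(x,y,h)=M(x,y,e)\qquad\text{for every role }y.
\end{equation}

\begin{lemma}\label{lem:symmetric}
If $G$ has no ladder of order $m$, then every homogeneous array of branching at least $2m$ is symmetric.
\end{lemma}
\begin{proof}
Otherwise there are roles $x,y$ and leaves $u_1,\dots,u_{2m}$, listed in increasing or in decreasing order, such that $A(x(u_i),y(u_j))$ is $1$ for $i<j$ and $0$ for $i>j$. Take $a_i=x(u_{2i-1})$ and $b_i=y(u_{2i})$.
\end{proof}

\begin{lemma}\label{lem:walk}
Consider a symmetric array of depth $d+1$ and branching $k\ge3$, roles $x_1,\dots,x_\ell$, and a nondecreasing surjection $\delta\colon[\ell]\to[d+1]$. Suppose that each $x_i$ has depth at most $\delta(i)$, and that
\begin{equation}\label{eq:link}
M(x_i,x_{i+1},\delta(i))\ne M(x_i,x_{i+1},\delta(i)-1)\qquad\text{for all }i<\ell.
\end{equation}
Then $G$ contains a tree pattern of depth $d$, length at most $\ell$ and branching $k$.
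\end{lemma}
\begin{proof}
Keep the roles with $\delta(i)\le d$ and view them as maps on $[k]^{\delta(i)}$. Conditions (P1) and (P2) hold, so it remains to make the vertices distinct.

By~\eqref{eq:link}, we have $x_i(u)\ne x_i(u')$ for leaves with $|u\wedge u'|=\delta(i)-1$. Suppose that $x_i(u)=x_j(v)$ for some leaves with $|u\wedge v|<\delta(i)$. As $k\ge3$, the shape of $(u,v)$ is also the shape of two pairs $(u_1,v_1)$ and $(u_2,v_1)$ with $|u_1\wedge u_2|=\delta(i)-1$. Homogeneity gives $x_i(u_1)=x_j(v_1)=x_i(u_2)$, a contradiction. So $x_i(u)=x_j(v)$ implies $|u\wedge v|\ge\max(\delta(i),\delta(j))$. Then $x_i$ and $x_j$ are the same map, and $\delta(i)=\delta(j)$. Whenever this happens with $i<j$, we delete $x_{i+1},\dots,x_j$ from the list, which preserves~\eqref{eq:link}.
\end{proof}

\section{Near-twin trees}\label{sec:trees}

In this section, we prove the implication (ii)$\Rightarrow$(iii) of Theorem~\ref{thm:structure}. Fix a pattern-free class $\CC$, with $m$, $d$ and $g$ as in Definition~\ref{def:pattern}, and put $e=d+1$.

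\subsection{Construction}

Let $G$ be a graph with an arbitrary order on its vertices, and let $t$ be a threshold. We define sets $V(G)=V_0\supseteq V_1\supseteq\cdots$. Given $V_i$, let $\Delta_i(x,y)$ be the number of vertices of $V_i$ that distinguish $x$ and $y$. Choose greedily a maximal set $V_{i+1}\subseteq V_i$ in which $\Delta_i(x,y)>t$ for all distinct $x,y$.

A vertex $a\in V_i-V_{i+1}$ has \emph{level} $i$. Its \emph{parent} $p(a)$ is the vertex of $V_{i+1}$ that minimizes $\Delta_i(a,\cdot)$, with ties broken by the order. Its set of \emph{links} $L(a)$ consists of the vertices of $V_i$ that distinguish $a$ and $p(a)$. By maximality, $|L(a)|\le t$.

We will choose $t$ so that $|V_e|=1$ for all $G\in\CC$. The parent function then defines a rooted tree of depth at most $e$, whose root has level $e$. The \emph{near-twin tree} $H_G$ is the structure on $V(G)$ with the levels as colors and with the parent and link relations. It can be computed in cubic time.

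For a non-root vertex $a$ of level $i$ and every $b\in V_i$, we have
\begin{equation}\label{eq:recover}
A(a,b)\equiv A(p(a),b)+[\,b\in L(a)\,]\pmod 2 .
\end{equation}
Given a pair of vertices, apply~\eqref{eq:recover} to the one of lower level, or to the first one if the levels are equal. After at most $2e$ steps both are equal to the root. So a fixed formula defines $G$ in $H_G$, and (iii) implies~(iv).

We choose the nearest parent, and break ties consistently, in order to obtain the following witnesses.

\begin{lemma}\label{lem:witness}
Let $a,a'$ have level $i$ and different parents. Then some vertex $w(a,a')\in V_i$ is adjacent to both of $a,p(a)$ and to neither of $a',p(a')$, or the other way round.
\end{lemma}
\begin{proof}
Put $p=p(a)$ and $p'=p(a')$. We have $\Delta_i(a,p)\le\Delta_i(a,p')$ and $\Delta_i(a',p')\le\Delta_i(a',p)$. By the tie-breaking rule, one of these inequalities is strict. Hence
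\begin{align*}
0&<\Delta_i(a,p')+\Delta_i(a',p)-\Delta_i(a,p)-\Delta_i(a',p')\\
&=2\sum_{w\in V_i}\bigl(A(w,a)-A(w,a')\bigr)\bigl(A(w,p)-A(w,p')\bigr).
\end{align*}
Any positive term gives the required vertex.
\end{proof}

\subsection{Bounding the depth}

\begin{lemma}\label{lem:depth}
There is $t$ such that $|V_e|=1$ for every $G\in\CC$.
\end{lemma}
\begin{proof}
We first show that for every $N$ there is $N'\ge N$ with the following property. If $t\ge N$ and $U\subseteq V_{i+1}$ has size $N'$, then $U$ contains $N$ disjoint pairs such that each pair is distinguished by $N$ vertices of $V_i$ that distinguish none of the other pairs. We call these vertices \emph{private} to the pair.

Indeed, for $x<y$ in $U$ fix distinct vertices $w_1(x,y),\dots,w_N(x,y)\in V_i$ that distinguish them. Color each triple $x<y<z$ by the values $A(w_j(x,y),z)$ and $A(w_j(y,z),x)$ for $j\le N$. Take a monochromatic set of size $2N$ and split it into consecutive pairs.

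Let $K$ be large. Put $N_{e-1}=K$ and $N_{h-1}=N_h'$, and let $t=N_0$. Suppose that $|V_e|\ge2$, so that $|V_{e-1}|>t$. Apply the property above to $V_{e-1}$, then to the private vertices of each resulting pair, and so on. This assigns a pair $y_h(u),y'_h(u)\in V_{e-h}$ to each node $u$ of $T_{e,K}$ of depth $1\le h<e$, and a vertex $y_e(u)=y_e'(u)$ to each leaf. The vertices assigned to a child of a non-root node $u$ distinguish the pair at $u$, and they do not distinguish the pairs at the siblings of $u$.

Regard the $y_h$ and $y_h'$ as roles. By Lemmas~\ref{lem:ramsey} and~\ref{lem:symmetric}, if $K$ is large enough, we can pass to a symmetric array of branching at least $\max(3,g(e))$. For $h<e$ and $z\in\{y_{h+1},y'_{h+1}\}$, we then have
\[M(y_h,z,h)\ne M(y_h',z,h)\qquad\text{and}\qquad M(y_h,z,h-1)=M(y_h',z,h-1).\]
So some $x\in\{y_h,y_h'\}$ satisfies $M(x,z,h)\ne M(x,z,h-1)$. Starting from $x_e=y_e$, we can therefore choose $x_{e-1},\dots,x_1$ satisfying~\eqref{eq:link} with $\delta(h)=h$. Lemma~\ref{lem:walk} gives a forbidden pattern.
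\end{proof}

\subsection{Bounding the tree rank}

Fix $t$ as in Lemma~\ref{lem:depth}. The next lemma completes the proof of (ii)$\Rightarrow$(iii).

\begin{lemma}\label{lem:treerank}
For every $r$ there is $K$, elementary in $r+g(3er)$, such that for no $G\in\CC$ does $H_G$ contain a subdivision of $T_{e,K}$ with paths of length at most $r$.
\end{lemma}
\begin{proof}
Suppose that there is such a subdivision. We replace each of its edges by a short sequence of roles, so that Lemma~\ref{lem:walk} applies. Put $k=g(3er)+t+2m+4$.

For a leaf $u$, list the non-root vertices on the subdivided branch to $u$ as $z_1(u),\dots,z_n(u)$, from the top. Here $n\le er$. Put $\delta(j)=h$ if $z_j(u)$ lies on the path replacing the $h$th edge of the branch, with its upper end excluded. By Lemma~\ref{lem:ramsey}, we may assume that the following do not depend on $u$: the number $n$, the function $\delta$, the level of each $z_j(u)$, and the relations of $H_G$ that hold between $z_j(u)$ and $z_{j+1}(u)$. Note that $z_j(u)=z_j(v)$ if and only if $|u\wedge v|\ge\delta(j)$. In particular, $z_j(u)$ is not the root of $H_G$.

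Put $w_j(u,v)=w(z_j(u),z_j(v))$ if these two vertices have different parents, and $w_j(u,v)=z_j(u)$ otherwise. Color each quadruple of leaves by all equalities and adjacencies among the vertices $z_j(u)$, $p(z_j(u))$ and $w_j(u,v)$, where $u,v$ range over the quadruple. By Lemma~\ref{lem:ramsey}, we may assume that the tree is $T_{e,3k}$ and that this color depends only on the shape. Both applications of the lemma need only an elementary $K$.

Keep the leaves whose coordinates are all congruent to $2$ modulo $3$. For such a leaf $u$, let $u^{+h}$ and $u^{-h}$ be obtained by adding and subtracting $1$ in coordinate $h$. On the kept leaves, consider the roles
\[z_j(u),\qquad p(z_j(u)),\qquad w_j(u,u^{+h}),\qquad w_j(u^{-h},u)\qquad\quad(1\le h\le\delta(j)).\]
They have depth at most $\delta(j)$. For kept leaves $u,v$, the shape of $(u,v)$ determines the shape of each quadruple $(u,u^{\pm h},v,v^{\pm h'})$. So these roles form a homogeneous array of branching $k$, which is symmetric by Lemma~\ref{lem:symmetric}. Call two roles $x,y$ \emph{$h$-tied} if $M(x,y,e)\ne M(x,y,h-1)$.

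\begin{claim}\label{cl:parent}
Let $a=z_j$, $\pi=p\circ a$ and $h\le\delta(j)$. Suppose that $\pi(u)\ne\pi(v)$ when $|u\wedge v|=h-1$. Then some role of depth at most $\delta(j)$ is $h$-tied to both $a$ and $\pi$.
\end{claim}
\begin{proof}
Put $w^+(u)=w_j(u,u^{+h})$ and $w^-(u)=w_j(u^{-h},u)$. The pairs $(u,u^{+h})$ and $(u^{-h},u)$ have the same shape, so by Lemma~\ref{lem:witness},
\[M(w^+,a,e)=M(w^+,\pi,e)\ne M(w^-,a,e)=M(w^-,\pi,e).\]
If $v>u$ are kept leaves with $|u\wedge v|=h-1$, then the triples $(u,u^{+h},v)$ and $(u^{-h},u,v)$ have the same shape. Hence $\alpha=M(w^\pm,a,h-1)$ and $\beta=M(w^\pm,\pi,h-1)$ do not depend on the sign. If $\alpha=\beta$, then one of $w^+,w^-$ is as required.

Suppose that $\alpha\ne\beta$. Take kept leaves $u_1,\dots,u_k$ with $|u_i\wedge u_l|=h-1$ for $i\ne l$. Then $w^+(u_l)$ distinguishes $a(u_i)$ and $\pi(u_i)$ exactly when $l\ne i$. So $w^+(u_2),\dots,w^+(u_k)$ are distinct members of $L(a(u_1))$. This contradicts $k-1>t$.
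\end{proof}

\begin{claim}\label{cl:edge}
Let $j<n$ and $h=\delta(j)$. There are roles $z_j=y_0,y_1,\dots,y_s=z_{j+1}$ of depth at most $\delta(j+1)$, with $1\le s\le3$, such that consecutive roles are $h$-tied.
\end{claim}
\begin{proof}
Name the roles $z_j,z_{j+1}$ as $a,b$, so that $b(u)$ is the parent or a link of $a(u)$, and put $\pi=p\circ a$. The role $b$ takes different values on leaves with $|u\wedge v|=h-1$. So if $b=\pi$, then Claim~\ref{cl:parent} applies.

Suppose that $b(u)\in L(a(u))$, so that $M(a,b,e)\ne M(\pi,b,e)$. We have $M(a,b,h-1)=M(\pi,b,h-1)$, since otherwise $k-1$ different values of $b$ would lie in $L(a(u))$. Hence $b$ is $h$-tied to $a$ or to $\pi$. In the first case we are done. In the second, $b(u)$ distinguishes $\pi(u)$ and $\pi(v)$ when $|u\wedge v|=h-1$. So Claim~\ref{cl:parent} gives a role $w$, and we use the sequence $a,w,\pi,b$ or its reverse.
\end{proof}

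We now concatenate these sequences, assigning a value of $\delta$ to each new role. Consider $j<n$ and $h=\delta(j)$. If $\delta(j+1)=h$, assign $h$ to all of $y_0,\dots,y_s$. Then~\eqref{eq:link} follows from~\eqref{eq:depth}.

Suppose that $\delta(j+1)=h+1$. Let $i$ be the largest index such that $y_i$ and $y_{i+1}$ are not $(h+1)$-tied. It exists, as $i=0$ qualifies by~\eqref{eq:depth}. Assign $h+1$ to $y_{i+1},\dots,y_s$, which again satisfy~\eqref{eq:link} by~\eqref{eq:depth}. To move the other roles up to depth $h$, renumber the kept leaves as $[k]^e$, and for $l\le i$ replace $y_l$ by
\[\hat y_l(u)=y_l(u_1,\dots,u_h,1,\dots,1).\]
Assign $h$ to these roles, and note that $\hat y_0=y_0$. From now on, use only the leaves with no coordinate equal to $1$. On these leaves, the array extended by all the roles $\hat y_l$ is still symmetric. For $l<i$, condition~\eqref{eq:link} holds for $\hat y_l,\hat y_{l+1}$ because $y_l,y_{l+1}$ are $h$-tied. At the junction, the choice of $i$ gives
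\[M(\hat y_i,y_{i+1},h)=M(y_i,y_{i+1},h)=M(y_i,y_{i+1},e)\ne M(y_i,y_{i+1},h-1)=M(\hat y_i,y_{i+1},h-1).\]
Lemma~\ref{lem:walk} now yields a tree pattern of depth $d$, length at most $3er$ and branching $k-1\ge g(3er)$, a contradiction.
\end{proof}

\section{Types in classes of bounded tree rank}\label{sec:types}

We now bound the number of types in the sparse structures obtained above, and show how to compute them. The algorithm could be taken from~\cite{GPSST}. We include a proof because we also need to know how the number of types grows with the signature. The following notion is a variant of the rankings of~\cite{GM}.

An \emph{$(r,b)$-layering} of depth $d$ of a structure $H$ is a sequence of sets $U_0=V(H)$, $U_1,\dots,U_{d-1}$, $U_d=\emptyset$ such that every ball of radius $r$ in $H-U_{i+1}$ contains at most $b$ elements of $U_i$.

\begin{lemma}\label{lem:layering}
Suppose that $H$ contains no subdivision of $T_{d,k}$ with paths of length at most $r$, where $k\ge2$. Then an $(r,b)$-layering of depth $d$ with $b=(r^2k^{d+1})^{r+1}$ can be computed in polynomial time.
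\end{lemma}
\begin{proof}
Put $s=rk^{d+1}$. Given $U_i$, for each element $v$ choose greedily a maximal family of paths of length at most $r$ from $v$ to $U_i-\{v\}$ that share only $v$. Put $v$ in $U_{i+1}$ if there are at least $s$ paths.

If $U_d\ne\emptyset$, we can embed the subdivision from the root downwards, placing nodes of depth $h$ in $U_{d-h}$. This succeeds because each element used earlier blocks at most one of the $s$ paths at the current node. Hence $U_d=\emptyset$.

If $v\notin U_{i+1}$, then by maximality every such family at $v$ has fewer than $rs$ paths. Take a breadth-first tree of a ball of radius $r$ in $H-U_{i+1}$, and prune it until all leaves are in $U_i$. Every node has fewer than $rs$ children, so at most $(rs)^{r+1}$ nodes remain.
\end{proof}

\begin{proposition}\label{prop:types}
For every $d$ there is $\lambda$ such that the following holds for all $q,\sigma$ and $k\ge2$. Consider the structures over a signature with $\sigma$ symbols that contain no subdivision of $T_{d,k}$ with paths of length at most $\exp_\lambda(q)$. They have at most $\exp_\lambda(q+\sigma+k)$ different rank-$q$ types. The type of such a structure with $n$ elements can be computed in time $\exp_\lambda(q+\sigma+k)\cdot n^{d+\Oh(1)}$.
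\end{proposition}
\begin{proof}
Let $r$ be obtained from $q$ by applying the map $q\mapsto q^*$ exactly $d$ times, and compute an $(r,b)$-layering. By induction on $i$, we compute types of colored induced substructures $B$ that avoid $U_i$. Each recursive call lowers $i$ by one and replaces the current rank $q$ by $q^*$, so all radii used are at most $r$. For $i=0$, the structure is empty.

Suppose that $B$ avoids $U_{i+1}$, and let $\bar a$ be a tuple of length at most $q$. Let $N$ be its $q^*$-neighborhood in $B$. Let $\bar s$ list $\bar a$ followed by the at most $qb$ elements of $N\cap U_i$. Delete $\bar s$ from $B[N]$, recording by new colors how the remaining elements are related to each entry of $\bar s$. The result avoids $U_i$, so we can compute its rank-$q^*$ type recursively. Call this type, together with the atomic type of $\bar s$, the \emph{code} of $\bar a$.

The code determines the rank-$q^*$ type of $\bar a$ in $B[N]$. By Lemma~\ref{lem:gaifman}, two tuples of $B$ of the same length $j$ and with the same code have the same rank-$(q-j)$ type. Build a tree of tuples of depth $q$ whose root is the empty tuple. The children of $\bar a$ are tuples $\bar av$, one for each code that occurs. The rank-$q$ type of $B$ can be read off, from the leaves upwards, from this tree labeled by atomic types.

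Let $E$ bound the number of codes. The tree has at most $(E+1)^q$ nodes, and each node causes at most $n$ recursive calls. The number of labeled trees bounds the number of types. So each of the $d$ levels of recursion adds a constant number of exponentials to the number of types, the length of their descriptions and the parameter dependence, and it adds a factor $n$ to the running time.
\end{proof}

\begin{lemma}\label{lem:rank}
Condition (iv) of Theorem~\ref{thm:structure} implies condition (i), in both versions.
\end{lemma}
\begin{proof}
Let $\CC$ be transduced from a class $\mathcal H$ whose tree rank is bounded by way of $d$ and $g$. Take $\lambda$ from Proposition~\ref{prop:types} and put $D=\lambda+1$. Suppose that $\psi$ transduces $T_{D,K}$ from a graph in $\CC$, where $K=\exp_D(z+1)$ and $z$ is chosen below. By composition, this tree is defined in a coloring of some $H\in\mathcal H$.

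By~\eqref{eq:sets}, each member of $\Ss_D(z)$ is represented by a rooted subtree with $z+1$ colors on its leaves: an inner node stands for the set of the values of its children. Mark the levels of this subtree by further colors. Different members of $\Ss_D(z)$ then give colorings of $H$ with different rank-$q$ types, over a signature of size $z+\sigma_0$. Here $q$ and $\sigma_0$ are $\Oh(|\psi|)$ and do not depend on $z$. Choose $z=q+\sigma_0+g(\exp_\lambda(q))+2$. By Proposition~\ref{prop:types},
\[\exp_{\lambda+1}(z)<|\Ss_D(z)|\le\exp_\lambda(2z),\]
which is false. So $\psi$ does not transduce $T_{D,K}$. If $g$ is elementary, then $K$ is elementary in~$|\psi|$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Decoding patterns without colors}\label{sec:decoding}

Fix the template $(\delta,M)$ of a tree pattern of depth $d$ and length $\ell$, and put $\mu=6\ell^3$. Let $T$ be a rooted tree with all leaves at depth $d$. The graph $\Gamma(T)$ has a vertex $x_i(u)$ for every $i\in[\ell]$ and every node $u$ of depth $\delta(i)$, and its edges are given by (P1). We say that this vertex has \emph{index} $i$ and \emph{sits at} $u$. Let $X(u)$ be the set of vertices sitting at $u$ or at its descendants.

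The key fact is that every copy of a sufficiently large pattern inside $\Gamma(T)$ is aligned with $T$.

\begin{lemma}\label{lem:rigid}
Let $\iota$ embed $\Gamma(T_{d,\mu})$ in $\Gamma(T)$ as an induced subgraph. For every node $u$ of $T_{d,\mu}$ of depth less than $d$, there is a node $u'$ of $T$ of the same depth with $\iota(X(u))\subseteq X(u')$.
\end{lemma}
\begin{proof}
The \emph{label} of a vertex $x$ of $\Gamma(T_{d,\mu})$ is the pair formed by the indices of $x$ and of $\iota(x)$. A node $v$ is \emph{mapped under} $v'$ if $\iota(X(v))\subseteq X(v')$. If $v$ has depth $h+1$, we call a pair of vertices of $X(v)$ with indices $i,j$ \emph{exceptional} if its adjacency differs from $M(i,j,h)$.

\begin{claim}\label{cl:connected}
The exceptional pairs form a connected graph on $X(v)$.
\end{claim}
\begin{proof}
It suffices to connect $x_i(w)\in X(v)$ to $x_{i+1}(w')$, where $w'$ is $w$ or a child of $w$. Suppose that this pair is not exceptional. By (P2), we get $M(i,i+1,\delta(i)-1)\ne M(i,i+1,h)$. So $\delta(i)-1>h$, and the siblings of $w$ are descendants of $v$. Take two of them, $w_1$ and $w_2$. Let $w_1'$ be $w_1$ or a child of $w_1$, of the same depth as $w'$. Then $x_i(w),x_{i+1}(w_1'),x_i(w_2),x_{i+1}(w')$ is a path of exceptional pairs.
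\end{proof}

\begin{claim}\label{cl:most}
Let $\VV$ be a set of siblings of depth $h+1$, all mapped under a node $u'$ of depth $h'$. Then all but at most $2\ell^2$ members of $\VV$ are mapped under children of $u'$. If $|\VV|>2\ell^2$, then $h'\le h$.
\end{claim}
\begin{proof}
Discard $v\in\VV$ if $X(v)$ contains a label that occurs under at most two members of $\VV$. At most $2\ell^2$ nodes are discarded. Let $v$ be a remaining node. No vertex of $X(v)$ is mapped to a vertex sitting at $u'$, as its label would occur only once.

Let $x,y\in X(v)$ be an exceptional pair with labels $(i,i')$ and $(j,j')$. Choose $x_1,y_1$ with the same labels under two further, distinct members of $\VV$. If $\iota(x)$ and $\iota(y)$ lie under different children of $u'$, then $M(i',j',h')=A(x,y)\ne M(i,j,h)$. But the pairs $xy_1$, $y_1x_1$ and $x_1y$ have adjacency $M(i,j,h)$. So the images of each of these pairs lie under a common child of $u'$, a contradiction. The first assertion now follows from Claim~\ref{cl:connected}.

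We prove the second by downward induction on $h$. Some $v\in\VV$ is mapped under a child of $u'$, so $h'<d$. This settles the case $h=d-1$. Otherwise, apply the induction hypothesis to the $\mu$ children of $v$.
\end{proof}

We prove the lemma by induction on the depth, the case of the root being trivial. Let $u$ be mapped under $u'$, both of depth $h\le d-2$. We must show that \emph{every} child of $u$ is mapped under a child of $u'$. Abbreviate $M(i,j,h)$ to $M(i,j)$, and let $R=\{i:\delta(i)>h\}$.

Call a label \emph{frequent} if it occurs under more than $4\ell^2+1$ children of $u$. Frequent labels belong to $R\times R$. By the choice of $\mu$, there is a map $f\colon R\to R$ such that each $(j,f(j))$ is frequent. For every $x\in X(u)$ with label $(i,i')$, we have
\begin{equation}\label{eq:frequent}
M(i,j)=M(i',f(j))\qquad\text{for all }j\in R.
\end{equation}
Indeed, by Claim~\ref{cl:most}, all but $2\ell^2$ children of $u$ are mapped under children of $u'$, and at most $2\ell^2$ are mapped under any single one. So there is a vertex $y$ with label $(j,f(j))$ such that $x,y$ do not lie under a common child of $u$, and $\iota(x),\iota(y)$ do not lie under a common child of $u'$. Both sides of~\eqref{eq:frequent} equal $A(x,y)$.

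Call $j_1,j_2\in R$ \emph{similar} if $M(i,j_1)=M(i,j_2)$ for all $i\in R$. By~\eqref{eq:frequent}, $M(i,j)=M(f(i),f(j))$ on $R$. Thus $f$ maps dissimilar indices to dissimilar indices, and so $f(R)$ meets every similarity class. It follows that $f$ also maps similar indices to similar indices.

Call an index $i$ with $\delta(i)\ge h$ \emph{sharp} if $M(i,j_1)\ne M(i,j_2)$ for some similar $j_1,j_2$. No index in $R$ is sharp, so $X(u)$ and $X(u')$ each contain exactly one vertex of each sharp index. By~\eqref{eq:frequent}, $\iota$ maps vertices of sharp index to vertices of sharp index. As $\iota$ is injective, it maps no other vertex of $X(u)$ to a vertex of sharp index.

Now let $v$ be any child of $u$. Let $x,y\in X(v)$ have labels $(i,i')$ and $(j,j')$, where $j'\in R$. Choose $j_0\in R$ such that $f(j_0)$ is similar to $j'$. Since $i'$ is not sharp, we obtain
\[M(i',j')=M(i',f(j_0))=M(i,j_0)=M(f(i),f(j_0))=M(f(i),j')=M(i,j),\]
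where the last step is~\eqref{eq:frequent} for $y$. So if $x,y$ is an exceptional pair, then $\iota(x)$ lies under the same child of $u'$ as $\iota(y)$. As $|X(v)|\ge\mu>\ell$, some vertex of $X(v)$ has an image with index in $R$. By Claim~\ref{cl:connected}, $v$ is mapped under a child of $u'$.
\end{proof}

\begin{lemma}\label{lem:encode}
Fix $d$. Suppose that a graph in $\CC$ contains a tree pattern of depth $d+1$, length $\ell$ and branching $k$. Alternatively, suppose that $\CC$ contains ladders of all orders, and let $\ell=1$ and $k$ be arbitrary. Put $\mu=6\ell^3$. Then there are formulas $\eta_1(x,y),\dots,\eta_d(x,y)$ without colors, of length polynomial in $\ell$, with the following property.

Let $T$ be a tree with all leaves at depth $d$, whose inner nodes have between $\mu$ and $k$ children. Then there is an induced subgraph $G_T$ of a graph in $\CC$ in which each $\eta_h$ defines an equivalence relation on a subset of the vertices. Its classes correspond to the nodes of $T$ of depth $h$, and inclusion of classes corresponds to the descendant relation. The formulas depend only on the template, and $G_T$ is computable in polynomial time from $T$ and the template.
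\end{lemma}
\begin{proof}
In the case of a tree pattern, extend $T$ to $T'$ by giving each leaf $\mu$ children, and let $G_T=\Gamma(T')$. The formula $\eta_h(x,y)$ says that there are an embedding $\iota$ of $\Gamma(T_{d+1,\mu})$ as an induced subgraph and a node $u$ of depth $h$ with $x,y\in\iota(X(u))$. It uses at most $\ell\mu^{d+1}$ existential quantifiers. If it holds, then $x$ and $y$ lie under a common node of depth $h$, by Lemma~\ref{lem:rigid}. The converse holds because any two nodes of $T'$ lie in a rooted copy of $T_{d+1,\mu}$.

In the case of ladders, Ramsey's theorem gives arbitrarily long ladders with disjoint sides, each side a clique or an independent set, with the same choice for all orders. This choice serves as the template. List the leaves of $T$ from left to right as $u_1,\dots,u_n$. From a long ladder, select vertices $a_1,\dots,a_n$ on one side and disjoint sets $B_0,\dots,B_n$ on the other, so that $a_i$ is adjacent to the vertices of $B_j$ exactly when $i\le j$. Take $|B_0|=|B_n|=2$, and $|B_j|=2+|u_j\wedge u_{j+1}|$ for the other $j$. These vertices induce $G_T$.

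Call two vertices twins if no third vertex distinguishes them. Each $a_i$ has two neighbors and two non-neighbors in $\bigcup_jB_j$, so it is not a twin of a vertex in this set. Hence the twin classes are the sets $B_j$ and the singletons $\{a_i\}$. Let $\eta_h(x,y)$ say that $x$ and $y$ have no twins, and that no vertex from a twin class of size between $2$ and $h+1$ distinguishes them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Section~\ref{sec:trees} and Lemma~\ref{lem:rank} give (ii)$\Rightarrow$(iii)$\Rightarrow$(iv)$\Rightarrow$(i). Suppose that (i) holds with $d$ and $g$, and that a graph in $\CC$ contains a tree pattern of depth $d+2$, length $\ell$ and branching $k\ge\max(6\ell^3,d+1)$. Apply Lemma~\ref{lem:encode} to $T=T_{d+1,k}$, and mark $G_T$ by a color. Assign to the nodes of depth at most $d$ distinct leaves below them. For each node, pick a vertex from the class of its leaf and color it by the depth of the node. Using the formulas $\eta_h$, a formula of length polynomial in $\ell$ now transduces $T_{d,k}$. Hence $k<g(\mathrm{poly}(\ell))$. The same argument shows that $\CC$ does not contain ladders of all orders. This proves (ii), in both versions.
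\end{proof}

\subsection{Complexity of model checking}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), compute the near-twin tree $H_G$, keeping any colors of the input. Translate $\phi$ into a sentence about $H_G$ using~\eqref{eq:recover}, and evaluate it using Proposition~\ref{prop:types}. By Theorem~\ref{thm:structure}, the number $k$ in that proposition can be taken elementary in $|\phi|$.

For (b), suppose that model checking on $\CC$ takes time $\exp_\lambda(|\phi|)\cdot|G|^c$. Put $j=\lambda+2$ and $d=j+3$. Hidden constants below depend only on $\lambda$ and $c$.

Let $F$ be a graph with $N$ vertices, where $N$ is large. Let $z$ be least such that $\exp_j(z)\ge N$. Then
\begin{equation}\label{eq:small}
\exp_{\lambda+1}(z+1)\le\exp_j(z-1)<N.
\end{equation}
By~\eqref{eq:sets}, we may identify the vertices of $F$ with members of $\Ss_j(z)$. Then $F$ is described by the set of its singletons and edges, which is a member of $\Ss_{j+2}(z)$. Given $\mu=6\ell^3$, represent a number $a\in\Ss_0(z)$ by a node with $\mu+a$ leaves as children. Represent a set by a node above $\mu$ copies of the tree of each of its elements. This turns $F$ into a tree $T$ of depth $d$. By~\eqref{eq:sets} and~\eqref{eq:small}, its inner nodes have between $\mu$ and $\mu N^2$ children.

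Suppose that Lemma~\ref{lem:encode} applies with some $\ell\le z$ and with $k=\mu N^2$. As $\CC$ is hereditary, it gives a graph $G_T\in\CC$ of size $N^{\Oh(1)}$. Two nodes represent the same number if they have equally many children. They represent the same set if their children represent the same elements. Hence a formula of length $z^{\Oh(1)}$ defines equality of the represented objects. Vertices of $F$ are the nodes of depth $2$ up to this equality, and edges are witnessed by nodes of depth $1$. So every sentence $\chi$ about $F$ translates into a sentence about $G_T$ of length $|\chi|\cdot z^{\Oh(1)}$. If $|\chi|\le z$, this length is at most $2^z$. By~\eqref{eq:small}, given the template, we can then decide whether $F\models\chi$ in time $N^{\Oh(1)}$.

Suppose that $\CC$ has unbounded rank. By Theorem~\ref{thm:structure}, it contains ladders of all orders, or tree patterns of depth $d+1$, of some fixed length, and of unbounded branching. There are finitely many templates of each length, so one template works for all $N$. If $z$ is smaller than $|\chi|$ or than a fixed constant, then $N$ is bounded by a computable function of $|\chi|$ and we use brute force. So model checking is fixed-parameter tractable on all graphs, which means that $\FPT=\AW$.

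Finally, suppose that $\CC$ does not have bounded elementary rank. For every $i$, the function $\ell\mapsto6\ell^3\exp_j(\ell+i)^2$ is elementary. By Theorem~\ref{thm:structure}, there is therefore some $\ell$ for which the reduction works with $z=\ell+i$ and $N=\exp_j(z)$. Let $\chi$ express the existence of a clique of size $s$, and build the template into a circuit. For every $s$, letting $i$ grow gives circuits of size $N^{\Oh(1)}$ for infinitely many $N$, with an exponent independent of $s$. This contradicts~(H).
\end{proof}

\section{The alternation hierarchy}\label{sec:alternation}

It remains to prove Theorem~\ref{thm:collapse}. Near-twin trees involve arbitrary choices, so a formula about $G$ cannot refer to them. We use them only to show that suitable parameters exist.

A \emph{$k$-flip} of a graph is given by a partition of its vertices into at most $k$ parts and a symmetric table $F(P,Q)\in\{0,1\}$. It reverses the adjacency of distinct $x\in P$ and $y\in Q$ when $F(P,Q)=1$. The idea of replacing arbitrary flips by definable ones comes from~\cite{BDG}. The following simple version is enough here.

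\begin{lemma}\label{lem:flip}
Let $G'$ be a $k$-flip of $G$. There are a set $C$ of at most $3k$ vertices and a flip $G''$ of $G$, whose parts are determined by adjacency to $C$, such that $G'$ and $G''$ differ only inside the $2$-neighborhood $N$ of $C$ in $G'$.
\end{lemma}
\begin{proof}
In each part $Q$, choose greedily up to three vertices at pairwise distance more than $2$ in $G'$, and let $C$ consist of all chosen vertices. Call $Q$ \emph{wide} if three were found. The other parts lie in $N$. Write $P(y)$ for the part of $y$. If $Q$ is wide, then $F(P(y),Q)$ is the majority of the adjacencies in $G$ between $y$ and $C\cap Q$.

Call $x$ \emph{regular} if there is a wide part $\hat P(x)$ such that $A(x,c)=F(\hat P(x),P(c))$ for all $c\in C$. If $x$ is regular, flip each pair $xy$ according to $F(\hat P(x),P(y))$. Leave the pairs of irregular vertices unchanged. By the majority rule, this depends only on adjacency to $C$. If both vertices are regular, it gives $F(\hat P(x),\hat P(y))$ in either order. Every $x\notin N$ is regular, and $\hat P(x)$ has the same row in $F$ as $P(x)$. So $G''$ agrees with $G'$ at $x$.
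\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
Let $\CC$ have bounded rank. Take $G\in\CC$ and $H=H_G$, let $e$ be as in Section~\ref{sec:trees}, and put $c=2e+1$. We first note an instance of the local composition principle used in~\cite{DGKPT}.

\begin{claim}\label{cl:separate}
For every $S\subseteq V(G)$ there is a flip of $G$, with a number of parts bounded in terms of $|S|$, in which every edge joins two vertices at distance at most $c$ in $H-S$.
\end{claim}
\begin{proof}
Let $S^+$ consist of $S$ and its ancestors. Color $x$ by the levels of its ancestors, including $x$, and by their equalities and links with each element of $S^+$. By~\eqref{eq:recover}, $A(x,y)$ is a sum of link indicators between ancestors of $x$ and ancestors of $y$. The colors determine which indicators occur, and the values of those involving $S^+$. Any other nonzero indicator gives a path of length at most $c$ from $x$ to $y$ in $H-S$. So for pairs with no such path, adjacency depends only on the colors, and we flip accordingly.
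\end{proof}

Put $R_0(q)=0$ and $R_{i+1}(q)=c(q^*+2)+R_i(q^*+1)$. Call a nonempty set $W\subseteq V(G)$ \emph{$(i,q,s,b)$-good} if there are an $(R_i(q),b)$-layering $U_0,\dots,U_e$ of $H$ and a set $S$ of at most $s$ vertices such that, in $H-S$, no vertex of $U_i$ is within distance $R_i(q)$ of $W-S$.

\begin{claim}\label{cl:collapse}
Let $i\le e$. For all $q,s,b$ and every sentence $\phi$ of rank at most $q$, there is a $\Sigma_{2i+2}$ sentence $\phi'$ that implies $\phi$ in all colored graphs, and is equivalent to $\phi$ on every coloring of $G[W]$ with $G\in\CC$ and $W$ being $(i,q,s,b)$-good.
\end{claim}
\begin{proof}
For $i=0$ we have $W\subseteq S$, and $\phi'$ lists the models of $\phi$ with at most $s$ vertices.

Let $W$ be $(i+1,q,s,b)$-good. Let $G'$ be the flip from Claim~\ref{cl:separate}, restricted to $W$, and let $C$ and $G''$ be given by Lemma~\ref{lem:flip}. Consider a ball $B$ of radius at most $q^*$ in $G''$. In $G'$, each vertex of $B$ is within distance $q^*+2$ of the center of $B$ or of $C$. Hence, in $H-S$, the set $B-S$ is within distance $c(q^*+2)$ of at most $|C|+1$ vertices of $W-S$. The balls of radius $R_{i+1}(q)$ around these vertices in $H-S$ avoid $U_{i+1}$, so each contains at most $b$ vertices of $U_i$. Adding those vertices to $S$ shows that $B$ is $(i,q^*+1,s',b)$-good, where $s'$ is bounded in terms of $s$ and $b$.

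The sentence $\phi'$ quantifies $C$ existentially and takes a disjunction over all flip tables. For each choice, we rewrite $\phi$ as a sentence of rank $q$ about $G''$, with the parts as additional colors. By Lemma~\ref{lem:gaifman}, this is a Boolean combination of basic sentences. Each local condition in them is a sentence $\psi$ of rank at most $q^*+1$ about a coloring of $G[B]$, where $B$ is a ball with its center marked. Using the induction hypothesis, replace positive occurrences of $\psi$ by $\psi'$, and negative ones by $\neg(\neg\psi)'$.

For every choice of $C$ and of the table, the result implies $\phi$. For the choice described above, it is equivalent to $\phi$. The new colors are defined without quantifiers, and membership in $B$ is existential. So at most two quantifier blocks are added.
\end{proof}

By Lemmas~\ref{lem:treerank} and~\ref{lem:layering}, for every $q$ there is $b$ such that $V(G)$ is $(e,q,0,b)$-good for all $G\in\CC$. So every sentence is equivalent to a $\Sigma_{2e+2}$ sentence on colorings of graphs from $\CC$. Free variables are handled by treating them as colors.

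Conversely, suppose that $\CC$ is hereditary and has unbounded rank, and that the hierarchy collapses to $\Sigma_a$. Fix $d$. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:encode}, fixed formulas define $T_{d,k}$ in a graph from $\CC$ of size polynomial in $k$, for all large $k$. Use a color to assign a bit to each leaf. One sentence evaluates the Boolean formula on $T_{d,k}$ whose levels alternate between conjunctions and disjunctions. An equivalent $\Sigma_a$ sentence gives circuits of depth $a+2$ and polynomial size for this function. For large $d$, this contradicts Sipser's depth hierarchy theorem~\cite{Sipser}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BDG} \'E.~Bonnet, J.~Dreier, J.~Gajarsk\'y, S.~Kreutzer, N.~M\"ahlmann, P.~Simon, and S.~Toru\'nczyk. Model checking on interpretations of classes of bounded local cliquewidth. In \emph{LICS}, 2022.

\bibitem{BDSZ} \'E.~Bonnet, J.~Duron, J.~Sylvester, and V.~Zamaraev. Symmetric-difference (degeneracy) and signed tree models. In \emph{MFCS}, 2024.

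\bibitem{DEMMPT} J.~Dreier, I.~Eleftheriadis, N.~M\"ahlmann, R.~McCarty, M.~Pilipczuk, and S.~Toru\'nczyk. First-order model checking on monadically stable graph classes. In \emph{FOCS}, 2024.

\bibitem{DGKPT} J.~Dreier, J.~Gajarsk\'y, S.~Kiefer, M.~Pilipczuk, and S.~Toru\'nczyk. Treelike decompositions for transductions of sparse graphs. In \emph{LICS}, 2022. arXiv:2201.11082.

\bibitem{DGP} J.~Dreier, J.~Gajarsk\'y, and M.~Pilipczuk. Efficient reversal of transductions of sparse graph classes. arXiv:2601.14906, 2026.

\bibitem{DMS} J.~Dreier, N.~M\"ahlmann, and S.~Siebertz. First-order model checking on structurally sparse graph classes. In \emph{STOC}, 2023. arXiv:2302.03527.

\bibitem{DMT} J.~Dreier, N.~M\"ahlmann, and S.~Toru\'nczyk. First-order model checking on monadically dependent graph classes. arXiv:2611.08143, 2026.

\bibitem{FG} M.~Frick and M.~Grohe. The complexity of first-order and monadic second-order logic revisited. \emph{Annals of Pure and Applied Logic}, 130:3--31, 2004.

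\bibitem{Gaifman} H.~Gaifman. On local and non-local properties. In \emph{Proceedings of the Herbrand Symposium}, pages 105--135, 1982.

\bibitem{GH} J.~Gajarsk\'y and P.~Hlin\v en\'y. Kernelizing MSO properties of trees of fixed height, and some consequences. \emph{Logical Methods in Computer Science}, 11(1), 2015.

\bibitem{GHLOR} J.~Gajarsk\'y, P.~Hlin\v en\'y, J.~Obdr\v z\'alek, D.~Lokshtanov, and M.~S. Ramanujan. A new perspective on FO model checking of dense graph classes. \emph{ACM Transactions on Computational Logic}, 21(4):28:1--28:23, 2020.

\bibitem{GM} J.~Gajarsk\'y and R.~McCarty. On classes of bounded tree rank, their interpretations, and efficient sparsification. In \emph{ICALP}, 2024.

\bibitem{GPSST} J.~Gajarsk\'y, M.~Pilipczuk, M.~Soko\l owski, G.~Stamoulis, and S.~Toru\'nczyk. Elementary first-order model checking for sparse graphs. In \emph{LICS}, 2024.

\bibitem{GKS} M.~Grohe, S.~Kreutzer, and S.~Siebertz. Deciding first-order properties of nowhere dense graphs. \emph{Journal of the ACM}, 64(3):17:1--17:32, 2017.

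\bibitem{Lampis} M.~Lampis. First order logic on pathwidth revisited again. In \emph{ICALP}, 2023.

\bibitem{Sipser} M.~Sipser. Borel sets and circuit complexity. In \emph{STOC}, pages 61--69, 1983.

\end{thebibliography}

\end{document}
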